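\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Prob}{\operatorname{Prob}}
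\newcommand{\df}{\operatorname{def}}
\newcommand{\II}{{\rm II}}
\newcommand{\III}{{\rm III}}

\begin{document}

\title{Unique factorization of strongly ergodic equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nontrivial ergodic equivalence relation is called prime if it is not a direct product of two nontrivial ones. We show that any two direct product decompositions of a strongly ergodic nonsingular equivalence relation have a common refinement. Unique prime factorization therefore holds for all strongly ergodic equivalence relations, of any type and with no assumption on their origin. We also show that a strongly ergodic prime which divides a product of two arbitrary ergodic equivalence relations divides one of them, and that it can be cancelled from any product.
\end{abstract}

\maketitle

\section{Introduction}

An ergodic equivalence relation is \emph{trivial} if it is of type ${\rm I}$. It is \emph{prime} if it is nontrivial and is not stably isomorphic to a product of two nontrivial equivalence relations. We write $\cR\cong\cS$ for stable isomorphism, and we say that $\cP$ \emph{divides} $\cR$ if $\cR\cong\cP\times\cQ$ for some $\cQ$. In this language, the main theorem of Marrakchi \cite{Ma17} is Euclid's lemma for the hyperfinite type $\II_1$ relation $\cR_0$: if $\cR_0$ divides a product of two ergodic type $\II_1$ relations, then it divides one of them. That theorem assumes nothing about the two components, and it raises the question of how much arithmetic the direct product has in general. Above all, one wants to know whether factorization into primes is unique.

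Uniqueness has been established for many particular classes since the work of Ozawa and Popa \cite{OP04} and of Monod and Shalom \cite{MS06}. These results rely on negative curvature \cite{Sa09, DHI16}, on nontrivial $1$-cohomology \cite{Ho16}, or on the structure of semisimple algebraic groups \cite{IM19, DH24}. See also \cite{Dr19} for product actions, and \cite{IS18, Sp21} for products with $\cR_0$. Our first theorem shows that strong ergodicity alone is enough. It covers type $\III$ relations, and it describes the isomorphism itself.

\begin{letterthm}\label{refinement}
Let $\cR_1$ and $\cR_2$ be strongly ergodic nonsingular equivalence relations and let $\theta:\cR_1\times\cR_2\to\cS_1\times\cS_2$ be a stable isomorphism. Then there are equivalence relations $\cT_{ij}$ and stable isomorphisms
$$\cR_i\cong\cT_{i1}\times\cT_{i2},\qquad \cS_j\cong\cT_{1j}\times\cT_{2j}\qquad(i,j=1,2)$$
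under which $\theta$ acts on equivalence classes as the map
$$(t_{11},t_{12},t_{21},t_{22})\mapsto(t_{11},t_{21},t_{12},t_{22}).$$
\end{letterthm}

The hypothesis holds for every p.m.p.\ action with spectral gap, and in particular for every ergodic p.m.p.\ action of a group with property (T). It does not exclude central sequences: the factor of a strongly ergodic relation can even be McDuff \cite{CJ82}. The main consequence is the following.

\begin{lettercor}\label{upf}
Let $\cR_1,\dots,\cR_n$ be strongly ergodic and prime, let $\cS_1,\dots,\cS_k$ be ergodic and nontrivial, and let $\theta:\prod_i\cR_i\to\prod_j\cS_j$ be a stable isomorphism. Then there are a partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_k$ into nonempty sets and stable isomorphisms $\theta_j:\prod_{i\in I_j}\cR_i\to\cS_j$ such that $\theta$ acts on classes as $\theta_1\times\dots\times\theta_k$. In particular:
\begin{itemize}
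\item[$(\rm i)$] If the $\cS_j$ are prime, then $k=n$ and $\cS_i\cong\cR_i$ after a permutation.
\item[$(\rm ii)$] If the $\cR_i$ are of type $\II_1$, then the fundamental groups satisfy $\cF(\cR_1\times\dots\times\cR_n)=\cF(\cR_1)\cdots\cF(\cR_n)$.
\end{itemize}
\end{lettercor}

Under a mild finiteness assumption, a prime factorization also exists. The next statement applies for instance to all infinite groups of finite virtual cohomological dimension.

\begin{lettercor}\label{existence}
Let $\Gamma$ be a countably infinite group which acts with finite stabilizers on a countable contractible simplicial complex of finite dimension. Then the orbit relation of every free strongly ergodic p.m.p.\ action of $\Gamma$ is a finite product of primes, which are unique up to order and stable isomorphism.
\end{lettercor}

When only one component is strongly ergodic, the description of $\theta$ in Theorem \ref{refinement} fails (Remark \ref{shear}). Our second theorem says that the two decompositions still have isomorphic refinements.

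\begin{letterthm}\label{exchange}
Let $\cP$ be strongly ergodic and let $\cQ,\cS_1,\cS_2$ be arbitrary ergodic nonsingular equivalence relations such that $\cP\times\cQ\cong\cS_1\times\cS_2$. Then there are decompositions $\cP\cong\cP_1\times\cP_2$ and $\cQ\cong\cQ_1\times\cQ_2$ such that $\cS_j\cong\cP_j\times\cQ_j$ for $j=1,2$.
\end{letterthm}

Thus Euclid's lemma holds for every strongly ergodic prime, and so does the cancellation law.

\begin{lettercor}\label{euclid}
Let $\cP$ be strongly ergodic and prime, and let $\cR,\cS$ be ergodic.
\begin{itemize}
\item[$(\rm i)$] If $\cP$ divides $\cR\times\cS$, then $\cP$ divides $\cR$ or $\cS$.
\item[$(\rm ii)$] If $\cP\times\cR\cong\cP\times\cS$, then $\cR\cong\cS$.
\end{itemize}
\end{lettercor}

We do not know whether item $(\rm i)$ of Corollary \ref{upf} remains true for all ergodic primes.

The proofs are guided by a classical fact about groups. If $P\times Q=S_1\times S_2$, then the composition of projections $P\to S_1\to Q$ has central image, so it is trivial when $P$ is perfect. We show that strongly ergodic relations behave like perfect groups. There are no commutators to work with, so the abelian object has to be found in another way. A martingale argument (Section \ref{sec_strong}) shows that the obstruction to a common refinement is a kind of measurable Latin square, which we call a \emph{web}. This step is modelled on the group configuration arguments of stability theory \cite{Pi96}. The small translations of a web approximately commute with its law, and we want to deduce that they generate something amenable (Section \ref{sec_web}). The difficulty is that the error is fixed, while the number of translations to be treated is unbounded. We overcome it in Section \ref{sec_average} by an averaging procedure which resets the error each time a translation is added. It combines the binomial estimate from Foguel's proof of the zero-two law \cite{Fo76} with von Neumann's idea of restoring a signal after every unreliable step \cite{vN56}. Finally, as in \cite{CJT64, IM19}, we recognize a product decomposition from the operation which mixes the coordinates of two points. Theorem \ref{exchange} also uses a separability argument in the spirit of \cite[Theorem A]{IM19}.

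\subsection*{Notations}
All spaces are standard Borel and all sets and maps are Borel. The image of a measure $\mu$ under a map $f$ is written $f\mu$. The norm $\|\cdot\|$ is the total variation norm, so singular probability measures are at distance $2$. A random variable $u$ is \emph{countably determined} by $v$ if there are maps $\xi_j$ such that $u\in\{\xi_j(v)\mid j\in\N\}$ almost surely. Equivalently, the conditional law of $u$ given $v$ is almost surely purely atomic. A property depending on $n$ holds \emph{with high probability} (w.h.p.) if it holds outside a set whose measure tends to $0$. This is preserved on passing to an absolutely continuous finite measure.

An equivalence relation $\cR$ on $(X,\mu)$ has countable classes, and $\mu$ is a quasi-invariant probability measure. We write $x\sim x'$ for equivalent points, and we fix a countable group $\Gamma_\cR$ which generates $\cR$ \cite{FM77}. For any probability measure $\lambda$ on $X$, its \emph{saturation} $\widetilde\lambda$ is a convex combination, with positive weights, of the measures $\gamma\lambda$, $\gamma\in\Gamma_\cR$. We call $\lambda$ \emph{ergodic} if invariant sets have $\lambda$-measure $0$ or $1$. The relation $\cR$ is \emph{strongly ergodic} if $\mu(U_n)(1-\mu(U_n))\to0$ whenever $\mu(\gamma U_n\triangle U_n)\to0$ for all $\gamma\in\Gamma_\cR$.

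Let $\cS$ be an equivalence relation on $(Y,\nu)$. A \emph{homomorphism} is a map $f:X\to Y$ which sends equivalent points to equivalent points. If this holds only on a conull set, we redefine $f$ to be constant on an invariant null set. A \emph{morphism} is a homomorphism with $f\mu\ll\nu$. We write $f\sim f'$ if $f(x)\sim f'(x)$ for a.e.\ $x$. A \emph{stable isomorphism} is a morphism which has an inverse up to $\sim$. For ergodic relations, this amounts to an isomorphism between restrictions to non-null sets. The \emph{image} of a homomorphism $f$ is the relation $\cS$ equipped with the measure $\widetilde{f\mu}$. We will use the following elementary facts.
\begin{itemize}
\item[(N1)] Two ergodic measures which are not mutually singular have equivalent saturations.
\item[(N2)] If $f:\cR\to\cS$ is a morphism and $\cS$ is ergodic, then $\widetilde{f\mu}$ is equivalent to $\nu$. So an $\cS$-invariant property which holds at $f(x)$ for a.e.\ $x$ holds $\nu$-a.e. In particular, a homomorphism $g$ defined on $\cS$ is a morphism as soon as $g\circ f$ is equivalent to a morphism.
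\item[(N3)] A morphism $f$ between ergodic relations is a stable isomorphism if and only if it is \emph{injective on classes}, meaning that $f(x)\sim f(x')$ implies $x\sim x'$ for $x,x'$ in a conull set. Indeed, such an $f$ is countable-to-one there, hence injective on a non-null set. By Fubini's theorem, if a product $f_1\times f_2$ of morphisms is a stable isomorphism, then so are $f_1$ and $f_2$.
\end{itemize}

\tableofcontents

\section{Two consequences of strong ergodicity}\label{sec_strong}

We begin by extending strong ergodicity from sets to fields of probability measures.

\begin{lem}\label{fields}
Let $\cR$ be strongly ergodic on $(X,\mu)$, let $\Omega$ be a probability space and consider maps $F_n:X\times\Omega\to\Prob(O_n)$. Suppose that $\|F_n(\gamma x,\omega)-F_n(x,\omega)\|\to0$ in measure for every $\gamma\in\Gamma_\cR$. Then $\|F_n(x,\omega)-F_n(x',\omega)\|\to0$ in measure on $X\times X\times\Omega$.

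In particular, if $f_n:X\times\Omega\to O_n$ satisfies $f_n(\gamma x,\omega)=f_n(x,\omega)$ w.h.p.\ for every $\gamma$, then there are maps $g_n$ such that $f_n(x,\omega)=g_n(\omega)$ w.h.p.
\end{lem}
\begin{proof}
Let $\delta>0$. By strong ergodicity, there are a finite set $K\subset\Gamma_\cR$ and $\kappa>0$ such that
\begin{equation}\label{poincare}
\iint d(x,x')\rd\mu(x)\rd\mu(x')\leq\delta+\kappa\sum_{\gamma\in K}\int d(\gamma x,x)\rd\mu(x)
\end{equation}
whenever $d(x,x')=|1_U(x)-1_U(x')|$ for some $U\subset X$.

Take $F:X\to\Prob(O)$ with $O$ finite. Let $\Pi$ be a Poisson process on $O\times[0,1]$ whose intensity is counting measure times Lebesgue measure. Let $U$ be the random set of all $x$ such that $\{(o,t)\mid t<F(x)(\{o\})\}$ contains an odd number of points of $\Pi$. The probability that $U$ separates $x$ from $x'$ is
$$d_F(x,x')=\tfrac12\big(1-e^{-2\|F(x)-F(x')\|}\big).$$
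Taking expectations, we see that $d_F$ satisfies \eqref{poincare}. This extends to arbitrary $O$ by monotone convergence along a generating sequence of finite partitions. Apply it to $F_n(\cdot,\omega)$, integrate over $\omega$, and let $n\to\infty$ and then $\delta\to0$. For the last assertion, use Dirac masses and take $g_n=f_n(x_n,\cdot)$ for a suitable $x_n$.
\end{proof}

It follows that finite products of strongly ergodic relations are strongly ergodic. The image of a strongly ergodic relation under a homomorphism $f:\cR\to\cS$ is strongly ergodic too. Indeed, if $(U_n)$ is asymptotically invariant in the image, then so is $(f^{-1}(U_n))$. Hence $1_{U_n}\circ f=c_n$ w.h.p.\ for some constants $c_n$, and then $1_{U_n}\circ\gamma\circ f=c_n$ w.h.p.\ for every $\gamma\in\Gamma_\cS$.

The second lemma produces asymptotically invariant fields from any measurable family of homomorphisms.

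\begin{lem}\label{overlap}
Let $\cR$ be strongly ergodic on $(X,\mu)$ and let $(Z,\nu)$ be a probability space. Let $f:X\times Z\to Y$ be such that every $f(\cdot,z)$ is a homomorphism from $\cR$ to $\cS$. Denote by $\lambda_y$ the conditional law of $z$ given $f(x,z)=y$, with respect to $\mu\otimes\nu$. Then for a.e.\ $(x,x',z)$, the measures $\lambda_{f(x,z)}$ and $\lambda_{f(x',z)}$ are not mutually singular.
\end{lem}
\begin{proof}
Fix an increasing generating sequence of finite partitions of $Z$, and let $U_n(z)$ be the atom of the $n$th partition which contains $z$. For $\lambda,\lambda'\in\Prob(Z)$, let $N(\lambda,\lambda')$ be the complement of the set of all $z$ such that
$$\|\lambda(\,\cdot\mid U_n(z))-\lambda'(\,\cdot\mid U_n(z))\|$$
is defined for all $n$ and tends to $0$. Put $\sigma=\lambda+\lambda'$ and
$$\phi(z)=\limsup_n\lambda(U_n(z))/\sigma(U_n(z)),$$
with $0/0=0$. This is a version of $\mathrm d\lambda/\mathrm d\sigma$ which is Borel in $(\lambda,\lambda',z)$. The martingale theorem, applied to $|\phi-t|$ for rational $t$, shows that the average of $|\phi-\phi(z)|$ over $U_n(z)$ tends to $0$ for $\sigma$-a.e.\ $z$. If moreover $0<\phi(z)<1$, both conditional measures are asymptotic in norm to $\sigma(\,\cdot\mid U_n(z))$. Therefore $N(\lambda,\lambda')$ is contained in the union of the $\lambda$-null set $N_0(\lambda,\lambda')=N(\lambda,\lambda')\cap\{\phi<1\}$ and the $\lambda'$-null set $N_1(\lambda,\lambda')=\{\phi=1\}$.

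For a.e.\ $(x,z)$, the point $y=f(x,z)$ satisfies
$$\forall\gamma\in\Gamma_\cS,\quad z\notin N_0(\lambda_y,\lambda_{\gamma y})\cup N_1(\lambda_{\gamma y},\lambda_y),$$
because these sets are $\lambda_y$-null. If $(x,z)$ and $(x',z)$ both have this property and $x\sim x'$, then $z\notin N(\lambda_{f(x,z)},\lambda_{f(x',z)})$. Hence Lemma \ref{fields} applies to $F_n(x,z)=\lambda_{f(x,z)}(\,\cdot\mid U_n(z))$, and $\|F_n(x,z)-F_n(x',z)\|\to0$ in measure. But this norm is constantly equal to $2$ when $\lambda_{f(x,z)}$ and $\lambda_{f(x',z)}$ are singular.
\end{proof}

\section{An averaging lemma for approximate sums}\label{sec_average}

This section involves no equivalence relation. Its aim is to show that transformations which approximately commute with an addition law can be made almost invisible, all at once, by forgetting only a countable amount of information.

Let $(Z,\nu)$ be a probability space. A \emph{blurring} of $(Z,\nu)$ is a probability measure $p$ on some space $Z\times O$, with first marginal $\nu$, for which $z$ is countably determined by $o$. A map $g:Z\to Z$ acts on measures on $Z\times O$ through $g\times\id$.

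An \emph{$r$-ary sum} on $(Z,\nu)$ is a map $\cK:Z^r\to\Prob(Z\times\Omega)$ with the following property. If $\mathbf z$ has law $\nu^{\otimes r}$ and $(z,\omega)$ has conditional law $\cK(\mathbf z)$, then $z$ has law $\nu$ and is countably determined by $(\mathbf z,\omega)$. The \emph{defect} of $g:Z\to Z$ is
$$\df_\cK(g)=\max_{1\leq i\leq r}\int\|\cK(g^{(i)}\mathbf z)-g\cK(\mathbf z)\|\rd\nu^{\otimes r}(\mathbf z),$$
where $g^{(i)}$ applies $g$ to the $i$th coordinate. The model to keep in mind is the addition of a compact abelian group, for which translations have defect $0$. The point of the next proposition is that $\eta$ does not depend on the size of $G$.

\begin{prop}\label{average}
Let $\cK$ be a $2r$-ary sum on $(Z,\nu)$, and let $\varepsilon,\eta>0$ satisfy
$$4r^{-1/2}+2^rr\varepsilon\leq\eta\leq1.$$
Let $G$ be a finite set of maps $g:Z\to Z$ with $\|g\nu-\nu\|\leq1$ and $\df_\cK(g)\leq\varepsilon$. Then there is a blurring $p$ such that $\|gp-p\|\leq\eta$ for all $g\in G$.
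\end{prop}
\begin{proof}
Say that a blurring $p$ is \emph{$g$-spread} if there is a positive measure $q$ of mass at least $1/4$ with $q\leq p$ and $gq\leq p$.

Suppose that $\xi$ is a probability measure with $\|g\xi-\xi\|\leq1$, and let $\phi$ be the density of $g\xi\wedge\xi$ with respect to $g\xi$. Then $\xi_0=(\phi\circ g)\cdot\xi$ has mass at least $1/2$ and satisfies $\xi_0\leq\xi$ and $g\xi_0\leq\xi$. This has two consequences. First, a blurring with $\|gp-p\|\leq1$ is $g$-spread. Second, every $g\in G$ has a $g$-spread blurring. Indeed, take $\xi=\nu$, let $\Delta:Z\to Z\times Z$ be the diagonal map, and put
$$q=\tfrac12\Delta\nu_0,\qquad p=q+gq+\Delta\big(\nu-\tfrac12\nu_0-\tfrac12g\nu_0\big).$$
This is a blurring because $z\in\{o,g(o)\}$ almost surely.

For a measure $\xi$ on $Z^{2r}\times O$, write $\cK\xi=\int\cK(\mathbf z)\otimes\delta_o\rd\xi(\mathbf z,o)$. If $p$ and $p'$ are blurrings, then so is
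$$p''=\cK(p^{\otimes r}\otimes p'^{\otimes r}).$$
We claim that $\|gp''-p''\|\leq\eta$ for every $g\in G$ such that $p$ or $p'$ is $g$-spread. The proposition follows by induction on $|G|$. At each step, $p$ is the blurring obtained for the previous elements and $p'$ is a spread blurring for the new one.

Suppose for instance that $p$ is $g$-spread, with $q$ of mass $\tau\geq1/4$. Let $M=\frac12(1+g)$, acting on measures, and write $p=Mq+s$ where $s\geq0$ has mass $1-\tau$. Expanding $p^{\otimes r}$ gives
$$p''=\sum_{I\subset\{1,\dots,r\}}\cK\Big(\prod_{i\in I}M^{(i)}\,\xi_I\Big),$$
where $\xi_I$ is the tensor product with $q$ in the positions $i\in I$, with $s$ in the other positions $i\leq r$, and with $p'$ in the last $r$ positions. If $\xi\geq0$ has a marginal on $Z^{2r}$ which is dominated by $\nu^{\otimes2r}$, then
$$\|\cK(M^{(i)}\xi)-M\cK\xi\|\leq\varepsilon/2.$$
Since $q$, $Mq$ and $s$ are dominated by $p$, we can use this to extract the operators $M^{(i)}$ one at a time. The term of index $I$ is therefore within $r\varepsilon/2$ of $M^{|I|}\cK\xi_I$.

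The absolute values of the coefficients of the polynomial $(t-1)\big(\frac{1+t}2\big)^k$ add up to $2^{1-k}\binom{k}{\lfloor k/2\rfloor}\leq2(k+1)^{-1/2}$. As $\xi_I$ has mass $\tau^{|I|}(1-\tau)^{r-|I|}$, we obtain
$$\|gp''-p''\|\leq2^rr\varepsilon+2\,\mathbf E\big[(k+1)^{-1/2}\big],$$
where $k$ is binomial with parameters $r$ and $\tau$. Finally $\mathbf E[(k+1)^{-1}]\leq((r+1)\tau)^{-1}\leq4/r$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We will need to pass from measures to their disintegrations. Let $p=\int\delta_z\otimes\Lambda_z\rd\nu(z)$ be a probability measure on $Z\times O$, and let $T:O\to O$ be any map. Suppose that $\|g\nu-\nu\|\leq\eta$ and that $g$ is injective outside a set of measure $\eta$. Then
\begin{equation}\label{disint}
\int\|\Lambda_{gz}-T\Lambda_z\|\rd\nu(z)\leq\|(g\times T)p-p\|+5\eta.
\end{equation}
Indeed, $\int\delta_{gz}\otimes\Lambda_{gz}\rd\nu(z)$ is within $\eta$ of $p$. Its difference with $(g\times T)p$ is $\int\delta_{gz}\otimes(\Lambda_{gz}-T\Lambda_z)\rd\nu(z)$, whose norm is at least the left side of \eqref{disint} minus $4\eta$.

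\section{Triviality of strongly ergodic webs}\label{sec_web}

Let $\cA$ on $(A,\mu_A)$ and $\cB$ on $(B,\mu_B)$ be strongly ergodic, and let $\cC$ on $(Z,\mu_Z)$ be ergodic. We say that a morphism $m:\cA\times\cB\to\cC$ is a \emph{web} if the following conditions hold.
\begin{itemize}
\item[(W1)] The maps $(a,b)\mapsto(a,m(a,b))$ and $(a,b)\mapsto(m(a,b),b)$ are morphisms into $\cA\times\cC$ and $\cC\times\cB$.
\item[(W2)] There are a strongly ergodic relation $\cP$ and a morphism $e:\cP\times\cC\to\cA\times\cB$ such that $m\circ e\sim\pr_\cC$.
\end{itemize}
Without strong ergodicity, the addition of the circle modulo a countable dense subgroup would be an example. This section is devoted to the following theorem.

\begin{thm}\label{web}
If $m:\cA\times\cB\to\cC$ is a web, then $\cC$ is trivial.
\end{thm}

A web is \emph{Latin} if $b$ is countably determined by $(a,m(a,b))$ and $a$ is countably determined by $(m(a,b),b)$.

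\begin{lem}\label{latin}
If $\cC$ is the target of a web, then it is the target of a Latin web.
\end{lem}
\begin{proof}
Let $\lambda_{a,z}$ be the conditional law of $b$ given $a$ and $m(a,b)=z$. By Lemma \ref{overlap}, applied to $f(a,b)=(a,m(a,b))$, the measures $\lambda_{a,m(a,b)}$ and $\lambda_{a',m(a',b)}$ are not singular for a.e.\ $(a,a',b)$. The second one is carried by a fiber of $m(a',\cdot)$, so
\begin{equation}\label{atom}
\lambda_{a,m(a,b)}\big(\{b'\mid m(a',b')=m(a',b)\}\big)>0.
\end{equation}
Choose $a_0$ such that \eqref{atom} holds almost everywhere when $a=a_0$, and also when $a'=a_0$. Put $\beta=m(a_0,\cdot)$.

Write $b\approx b'$ if $m(a,b)\sim m(a,b')$ for a.e.\ $a$. By ergodicity of $\cA$, a non-null set of $a$ is enough. By \eqref{atom} with $a=a_0$, the relation $\approx$ has positive measure for the relatively independent self-joining of $\mu_B$ over $\beta$. Represent $\lambda_{a_0,z}$ as the law of $s(z,t)$, with $s$ Borel and $t$ uniform in $[0,1]$. Fixing a suitable $t$, we get a map $s:Z\to B$ such that
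$$E=\{b\in B\mid b\approx s(\beta(b))\}$$
is non-null. Let $\overline\cB$ be the subrelation of $\cC$ formed by the pairs $(c,c')$ with $s(c)\approx s(c')$. Choose $\rho:B\to E$ with $\rho(b)\sim b$ a.e. Then $q=\beta\circ\rho$ is a homomorphism from $\cB$ to $\overline\cB$. Equipped with the saturation of $q\mu_B$, the relation $\overline\cB$ is strongly ergodic.

The map $\overline m(a,c)=m(a,s(c))$ is almost everywhere a homomorphism from $\cA\times\overline\cB$ to $\cC$, and
$$\overline m\circ(\id\times q)\sim m.$$
By (N2), it is a morphism and satisfies (W1). It satisfies (W2) with $(\id\times q)\circ e$. By \eqref{atom} with $a'=a_0$, the point $\beta(b)$ is almost surely an atom of $\beta\lambda_{a,m(a,b)}$. So for a.e.\ $(a,c)$, the point $c$ is $\cC$-equivalent to an atom of $\beta\lambda_{a,z}$ for some $z\sim\overline m(a,c)$. Thus $c$ is countably determined by $(a,\overline m(a,c))$.

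Now apply the same construction to the first variable of $\overline m$. The property just obtained says that almost every map $\overline m(a,\cdot)$ is countable-to-one on a conull set. It is preserved, because the new maps are pointwise equivalent to the old ones.
\end{proof}

From now on, $m$ is a Latin web. Put $\mu=\mu_A\otimes\mu_B$ and $\nu=m\mu\ll\mu_Z$. By the Lusin--Novikov theorem, there is a map $i:A\times B\to\N$, almost everywhere nonzero, such that both maps in (W1) are injective on each set $\{i=j\}$, $j\geq1$. For $\gamma\in\Gamma_\cB$, choose $c_\gamma:A\times B\to\Gamma_\cC$ with
$$m(a,\gamma b)=c_\gamma(a,b)\,m(a,b).$$

We need some vocabulary. A sequence of maps $g_n$ from a probability space $(X,\pi)$ to itself is \emph{small} if $\|g_n\lambda-\lambda\|\to0$ for every finite measure $\lambda\ll\pi$, and $g_n$ is injective on a set of measure tending to $1$. Small sequences form a group, modulo equality w.h.p. They remain small for every probability measure absolutely continuous with respect to $\pi$, and after taking the product with an identity map. A property which holds w.h.p.\ at $x$ also holds w.h.p.\ at $g_nx$. Moreover,
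\begin{equation}\label{lusin}
\phi(g_nx)=\phi(x)\ \text{ w.h.p., for every countably valued map }\phi.
\end{equation}
A small sequence is \emph{central} for an equivalence relation $\cR$ on $(X,\pi)$ if $g_n\gamma=\gamma g_n$ w.h.p.\ for all $\gamma\in\Gamma_\cR$. Central sequences form a subgroup.

\begin{lem}\label{pass}
Let $(h_n)$ be a central sequence for $\cB$. Then there are small sequences $(f_n)$ on $(A,\mu_A)$ and $(g_n)$ on $(Z,\nu)$ such that
$$m(f_na,b)=g_nm(a,b)=m(a,h_nb)\quad\text{w.h.p.}$$
\end{lem}
\begin{proof}
The sequence $T_n=\id\times h_n$ is central for $\cA\times\cB$. Let $u\sim v$ be two random points of $A\times B$ whose laws are absolutely continuous with respect to $\mu$, and let $\sigma$ be a random element of $\Gamma_\cC$. Then
\begin{equation}\label{cocycle}
m(v)=\sigma\,m(u)\ \text{ a.s.}\quad\Longrightarrow\quad m(T_nv)=\sigma\,m(T_nu)\ \text{ w.h.p.}
\end{equation}
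To see this, we may assume that $\sigma$ is constant and that $v=\gamma u$ for a fixed $\gamma\in\Gamma_\cA\times\Gamma_\cB$. Then $T_nv=\gamma T_nu$ w.h.p., and we apply \eqref{lusin} to the indicator function of $\{w\mid m(\gamma w)=\sigma m(w)\}$.

Take $e$ as in (W2), choose $\sigma(x,z)\in\Gamma_\cC$ with $\sigma(x,z)\,m(e(x,z))=z$, and put
$$s_n(x,z)=\sigma(x,z)\,m(T_ne(x,z)).$$
By \eqref{cocycle}, we have $s_n(kx,\gamma z)=\gamma s_n(x,z)$ w.h.p.\ for all $k\in\Gamma_\cP$ and $\gamma\in\Gamma_\cC$. Since $\cP$ is strongly ergodic, Lemma \ref{fields} gives maps $g_n$ with $s_n(x,z)=g_n(z)$ w.h.p. They commute w.h.p.\ with every element of $\Gamma_\cC$, with respect to $\mu_Z$. It follows that $m\circ T_n=g_n\circ m$ w.h.p.\ at the point $e(x,z)$. By \eqref{cocycle} again, the same holds at each of its translates under $\Gamma_\cA\times\Gamma_\cB$. By (N2),
$$m\circ T_n=g_n\circ m\quad\text{w.h.p.\ for }\mu.$$
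Every finite measure $\lambda\ll\nu$ is the image under $m$ of a measure $\lambda'\ll\mu$, so $\|g_n\lambda-\lambda\|\to0$. The same construction applied to the inverse of $(h_n)$ yields a left inverse of $g_n$ w.h.p. Thus $(g_n)$ is small for $\nu$.

Next, the map $\Psi(a,b)=(m(a,b),i(a,b),b)$ is injective on the conull set $\{i\neq0\}$. By (W1), the measure $\Psi\mu$ is absolutely continuous with respect to a product measure, hence with respect to the product of its own marginals. So $g_n\times\id\times\id$ is small for $\Psi\mu$, and
$$T_n'=\Psi^{-1}\circ(g_n\times\id\times\id)\circ\Psi$$
is defined w.h.p.\ and is small for $\mu$. Write $T'_n(a,b)=(t_n(a,b),b)$. Let $\gamma\in\Gamma_\cB$. Using \eqref{lusin} for $T_n'$, we find that w.h.p.
\begin{align*}
\Psi(t_n(a,b),\gamma b)&=\big(c_\gamma(a,b)\,g_nm(a,b),\ i(a,\gamma b),\ \gamma b\big)\\
&=\big(g_nm(a,\gamma b),\ i(a,\gamma b),\ \gamma b\big)=\Psi(t_n(a,\gamma b),\gamma b).
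\end{align*}
Hence $t_n(a,\gamma b)=t_n(a,b)$ w.h.p. Since $\cB$ is strongly ergodic, Lemma \ref{fields} gives $T_n'=f_n\times\id$ w.h.p. Then $(f_n)$ is small and $m(f_na,b)=g_nm(a,b)$ w.h.p.
\end{proof}

\begin{lem}\label{sums}
For every $r\geq2$, there is an $r$-ary sum $\cK_r$ on $(Z,\nu)$ such that $\df_{\cK_r}(g_n)\to0$ for every sequence $(g_n)$ given by Lemma \ref{pass}.
\end{lem}
\begin{proof}
Let $(a,b)$ and $\omega=(a',b')$ be independent with law $\mu$, and put
$$z_1=m(a,b'),\qquad z_2=m(a',b),\qquad z=m(a,b).$$
Then $(z_1,z_2)$ has law $\nu\otimes\nu$ and $z$ has law $\nu$. Since the web is Latin, $z$ is countably determined by $(z_1,z_2,\omega)$. So the conditional law $\cK_2(z_1,z_2)$ of $(z,\omega)$ is a binary sum. Replacing $a$ by $f_na$ changes the joint law by $o(1)$ in norm, and w.h.p.\ it replaces $(z_1,z_2,z,\omega)$ by $(g_nz_1,z_2,g_nz,\omega)$. Likewise, replacing $b$ by $h_nb$ gives $(z_1,g_nz_2,g_nz,\omega)$. By \eqref{disint}, applied over $Z^2$, we get $\df_{\cK_2}(g_n)\to0$.

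To define $\cK_{r+1}(\mathbf z,z')$, draw $(z'',\omega)$ from $\cK_r(\mathbf z)$, then draw $(z,\omega')$ from $\cK_2(z'',z')$, and return $(z,(\omega,\omega'))$. This is an $(r+1)$-ary sum, and $\df_{\cK_{r+1}}\leq\df_{\cK_r}+\df_{\cK_2}$.
\end{proof}

We now construct central sequences. Put $L_a(b)=(m(a,b),i(a,b))$. For a.e.\ $a$, we have $i(a,\cdot)\neq0$ a.e., and $L_a\mu_B$ is absolutely continuous with respect to $\mu_Z$ times counting measure. Fix a Polish topology on $A$. By Lusin's theorem, there is a non-null compact set $D$ of such points $a$ on which the following maps are continuous:
\begin{itemize}
\item the maps $a\mapsto L_a\lambda$ in norm, for $\lambda$ in a countable dense set of finite measures $\lambda\ll\mu_B$, and hence for all such $\lambda$;
\item the maps $a\mapsto i(a,\cdot)$ and $a\mapsto c_\gamma(a,\cdot)$, $\gamma\in\Gamma_\cB$, for convergence in measure.
\end{itemize}
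Fix $a_0$ in the support of $\mu_A|_D$, and let $L_{a_0}^{-1}$ be the inverse of the restriction of $L_{a_0}$ to $\{i(a_0,\cdot)\neq0\}$. For $a\in D$, let $B_a$ be the domain of $L_{a_0}^{-1}\circ L_a$. Let $t_a$ be equal to this injective map on $B_a$, and to the identity elsewhere. Thus
\begin{equation}\label{translation}
m(a_0,t_ab)=m(a,b)\quad\text{and}\quad i(a,b)\neq0\qquad\text{for all }b\in B_a.
\end{equation}

\begin{lem}\label{central}
If $a_n\to a_0$ in $D$, then $\mu_B(B_{a_n})\to1$ and $(t_{a_n})$ is a central sequence for $\cB$.
\end{lem}
\begin{proof}
We have $\|L_{a_n}\lambda-L_{a_0}\lambda\|\to0$ for all $\lambda\ll\mu_B$. So $\mu_B(B_{a_n})\to1$ and $(t_{a_n})$ is small. Let $\gamma\in\Gamma_\cB$ and $b'=t_{a_n}b$. By \eqref{lusin}, \eqref{translation} and the choice of $D$, we have w.h.p.
\begin{align*}
L_{a_0}(\gamma b')&=\big(c_\gamma(a_0,b')\,m(a_0,b'),\ i(a_0,\gamma b')\big)\\
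&=\big(c_\gamma(a_n,b)\,m(a_n,b),\ i(a_n,\gamma b)\big)=L_{a_n}(\gamma b).
\end{align*}
This means that $\gamma t_{a_n}b=t_{a_n}\gamma b$ w.h.p.
\end{proof}

\begin{proof}[Proof of Theorem \ref{web}]
Suppose first that $\mu_A$ has an atom $a_1$. Then the law of $(m(a,b),b)$ is carried by $\{(z,b)\mid z\sim m(a_1,b)\}$. By (W1), this set is non-null for $\mu_Z\otimes\mu_B$. So $\mu_Z$ has an atom and $\cC$ is trivial.

Suppose now that $\mu_A$ is diffuse. Let $K\subset\Gamma_\cA$ be finite and let $0<\eta<1/4$. We will construct a field $F$ of probability measures over $A$ such that
\begin{gather}
\forall k\in K,\quad\int\|F(ka)-F(a)\|\rd\mu_A(a)\leq18\eta,\label{inv}\\
\|F(a)-F(a')\|\geq1\quad\text{for a.e. }(a,a').\label{sep}
\end{gather}
As $K$ and $\eta$ are arbitrary, this will contradict Lemma \ref{fields}.

Choose $r$ and $\varepsilon$ as in Proposition \ref{average}. For $a,a'\in D$, let $h_{a,a'}$ be the map which sends $t_ab$ to $t_{a'}b$ for $b\in B_a\cap B_{a'}$, and which is the identity elsewhere. If $a_n,a_n'\to a_0$, then $(h_{a_n,a_n'})$ is central by Lemma \ref{central}. Lemmas \ref{pass} and \ref{sums}, applied to such sequences, show that $a_0$ has a neighborhood $V$ in $D$ with the following properties for all $a,a'\in V$.
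\begin{itemize}
\item[(a)] We have $\mu_B(B_a)\geq1-\eta$ and $\|t_a\mu_B-\mu_B\|\leq\eta$.
\item[(b)] There is a map $g:Z\to Z$, injective outside a set of $\nu$-measure $\eta$, with $\|g\nu-\nu\|\leq\eta$ and $\df_{\cK_{2r}}(g)\leq\varepsilon$, such that $m\circ(\id\times h_{a,a'})=g\circ m$ outside a set of $\mu$-measure $\eta$.
\end{itemize}
The set $V$ is non-null, so there is $\rho:A\to V$ with $\rho(a)\sim a$ on a conull set, to which we restrict from now on.

If $a\sim a'$, then \eqref{translation} shows that $h_{a,a'}(b)$ is either $b$ or of the form $L_{a_0}^{-1}(\gamma m(a_0,b),j)$ with $\gamma\in\Gamma_\cC$ and $j\in\N$. All these maps are thus obtained by patching a fixed countable family of maps. Hence the set $\{h_{a,a'}\mid a,a'\in V,\ a\sim a'\}$ is separable for the pseudodistance $\mu_B(\{h\neq h'\})$. We can therefore choose a finite subset $H$ of it with the following property: for every $k\in K$ and all $a$ outside a set of measure $\eta$, the map $h_{\rho(a),\rho(ka)}$ is within $\eta$ of an element of $H$.

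Apply Proposition \ref{average} to the maps $g$ associated by (b) with the elements of $H$. We get a blurring $\int\delta_z\otimes\Lambda_z\rd\nu(z)$, and \eqref{disint} gives $\int\|\Lambda_{gz}-\Lambda_z\|\rd\nu(z)\leq6\eta$ for each of these maps. Put
$$\Lambda'_b=\int\delta_a\otimes\Lambda_{m(a,b)}\rd\mu_A(a).$$
Since the web is Latin, $\int\delta_b\otimes\Lambda_b'\rd\mu_B(b)$ is a blurring of $(B,\mu_B)$. By (b),
$$\forall h\in H,\quad\int\|\Lambda'_{hb}-\Lambda'_b\|\rd\mu_B(b)\leq8\eta.$$
We define
$$F(a)=\int\delta_b\otimes\Lambda'_{t_{\rho(a)}b}\rd\mu_B(b).$$

Let $k\in K$, and suppose that $h=h_{\rho(a),\rho(ka)}$ is within $\eta$ of $H$. Then $\int\|\Lambda'_{hb}-\Lambda'_b\|\rd\mu_B(b)\leq10\eta$. By (a), we have $t_{\rho(ka)}=h\circ t_{\rho(a)}$ outside a set of measure $2\eta$, and $t_{\rho(a)}\mu_B$ is within $\eta$ of $\mu_B$. Hence
$$\|F(ka)-F(a)\|\leq4\eta+2\eta+10\eta.$$
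The exceptional points $a$ contribute at most $2\eta$ to the integral, which proves \eqref{inv}.

Finally, choose maps $\xi_j$ such that, for a.e.\ $b$, we have $b\in\{\xi_j(o)\mid j\in\N\}$ for $\Lambda'_b$-a.e.\ $o$. Let
$$E_a=\{(b,o)\mid i(\rho(a),b)\neq0\ \text{ and }\ m(\rho(a),b)=m(a_0,\xi_j(o))\text{ for some }j\}.$$
By (a) and \eqref{translation}, we have $F(a)(E_a)\geq1-2\eta\geq1/2$. On the other hand, a given pair $(b,o)$ lies in $E_a$ for only countably many $a$, by the choice of $i$ and because $\rho$ is countable-to-one. Since $\mu_A$ is diffuse, Fubini's theorem gives $F(a')(E_a)=0$ for a.e.\ $(a,a')$. This proves \eqref{sep}.
\end{proof}

\section{Proof of Theorem \ref{refinement}}

We deduce Theorem \ref{refinement} from the following splitting result, in which $e$ need not be an isomorphism.

\begin{thm}\label{split}
Let $\cP$ on $(X,\mu_X)$ be strongly ergodic, and let $\cQ$ on $(Z,\mu_Z)$, $\cS_1$ and $\cS_2$ be ergodic. Let $e=(e_1,e_2):\cP\times\cQ\to\cS_1\times\cS_2$ and $m:\cS_1\times\cS_2\to\cQ$ be morphisms with $m\circ e\sim\pr_\cQ$.
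\begin{itemize}
\item[$(\rm i)$] There are ergodic relations $\cQ_j$, morphisms $m_j:\cS_j\to\cQ_j$ and a stable isomorphism $\psi:\cQ\to\cQ_1\times\cQ_2$ such that $\psi\circ m\sim m_1\times m_2$.
\item[$(\rm ii)$] Let $\cP_j^z$ be the image of $\cP$ under $e_j(\cdot,z)$. Then for a.e.\ $z$, the map $e(\cdot,z)$ is a morphism from $\cP$ to $\cP_1^z\times\cP_2^z$.
\end{itemize}
\end{thm}
\begin{proof}
Let $(x,z)$ have law $\mu_X\otimes\mu_Z$ and put $y_j=e_j(x,z)$. The conditional law of $y_j$ given $z$ is the ergodic measure $\nu_j^z=e_j(\cdot,z)\mu_X$. Let $\lambda^j_y$ be the conditional law of $z$ given $y_j=y$. It is almost surely ergodic too. Indeed, $z\sim m(y_1,y_2)$, and given one coordinate, the other has an absolutely continuous law in an ergodic relation. Given $(x,z)$, we draw independent points $z_1$ and $z_2$ with laws $\lambda^1_{y_1}$ and $\lambda^2_{y_2}$. We make three observations.
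\begin{itemize}
\item[(1)] \emph{The law of $(z_1,z_2)$ is $\ll\mu_Z\otimes\mu_Z$, and the conditional law of $(y_1,y_2)$ given $(z_1,z_2)$ is $\ll\nu_1^{z_1}\otimes\nu_2^{z_2}$.} Indeed, the law of $(y_1,y_2)$ is absolutely continuous with respect to the product of its marginals. So the same holds for the law of $((y_1,z_1),(y_2,z_2))$, and $(y_j,z_j)$ has the same law as $(y_j,z)$.
\item[(2)] \emph{The conditional law of $x$ given $(z,z_1,z_2)$ is $\ll\mu_X$.} Indeed, by Lemma \ref{overlap} and (N1), we can fix $x'$ such that $\lambda^j_{y_j}$ is almost surely absolutely continuous with respect to the saturation of $\lambda^j_{e_j(x',z)}$. This last measure depends on $z$ only.
\item[(3)] \emph{The measures $\nu_j^z$ and $\nu_j^{z_j}$ almost surely have equivalent saturations.} Indeed, by (2), the conditional law of $y_j$ given $(z,z_j)$ is $\ll\nu_j^z$. The law of $(y_j,z,z_j)$ is symmetric in $z$ and $z_j$, so this conditional law is also $\ll\nu_j^{z_j}$, and (N1) applies.
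\end{itemize}

Now condition on a typical value of $(z_1,z_2)$. The relations $\cA=\cP_1^{z_1}$ and $\cB=\cP_2^{z_2}$ are strongly ergodic. By (1), the saturation of the conditional law of $(y_1,y_2)$ is equivalent to the measure of $\cA\times\cB$. Let $\cC$ be the relation $\cQ$ equipped with the saturation of the conditional law of $z$. As $z\sim m(y_1,y_2)$, it is the image of $\cA\times\cB$ under $m$, and it is ergodic. By (2), the saturation of the conditional law of $(x,z)$ is equivalent to the measure of $\cP\times\cC$. Hence $e:\cP\times\cC\to\cA\times\cB$ is a morphism, and (W2) holds. By (2) and (3), if we further condition on $z$, the law of $y_j$ is absolutely continuous with respect to the saturation of $\nu_j^{z_j}$. This gives (W1).

So $m:\cA\times\cB\to\cC$ is a web, and $\cC$ is trivial by Theorem \ref{web}. In particular, $z$ is almost surely an atom of $\cC$, so $e(\cdot,z):\cP\to\cA\times\cB$ is a morphism. Together with (3), this proves $(\rm ii)$.

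The triviality of $\cC$ says that the class of $m(e_1(x_1,z_1),e_2(x_2,z_2))$ is essentially independent of $(x_1,x_2)$. The set of pairs $(z_1,z_2)$ with this property is $\cQ\times\cQ$-invariant, and it is non-null by (1). So it is conull. Fix a typical $(x_1,x_2)$ and put $F(z_1,z_2)=m(e_1(x_1,z_1),e_2(x_2,z_2))$. Then $F$ is a homomorphism, and (N2), applied to $e\times e$, gives
$$m(y_1,y_2')\sim F\big(m(y_1,y_2),m(y_1',y_2')\big)\quad\text{for a.e. }(y_1,y_2,y_1',y_2').$$
Choose a typical pair $(y_1^0,y_2^0)$ and put
$$m_1=m(\cdot,y_2^0),\qquad m_2=m(y_1^0,\cdot),\qquad z^0=m(y_1^0,y_2^0).$$
Let $\cQ_j$ be the image of $m_j$, and let $\psi(z)=(F(z,z^0),F(z^0,z))$. Specializing the identity above in three ways, we obtain
$$\psi\circ m\sim m_1\times m_2\qquad\text{and}\qquad F\circ(m_1\times m_2)\sim m.$$
By (N2), the homomorphisms $\psi:\cQ\to\cQ_1\times\cQ_2$ and $F:\cQ_1\times\cQ_2\to\cQ$ are morphisms, and they are inverse to each other.
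\end{proof}

\begin{proof}[Proof of Theorem \ref{refinement}]
For $i=1,2$, apply Theorem \ref{split} with $\cQ=\cR_i$, with $\cP$ the other component, and with $e=\theta$ and $m=\pr_i\circ\theta^{-1}$. We get stable isomorphisms $\psi_i:\cR_i\to\cT_{i1}\times\cT_{i2}$ and morphisms $m_{ij}:\cS_j\to\cT_{ij}$ such that $\psi_i\circ\pr_i\circ\theta^{-1}\sim m_{i1}\times m_{i2}$. After exchanging the two middle coordinates, $(\psi_1\times\psi_2)\circ\theta^{-1}$ is therefore equivalent to $\chi_1\times\chi_2$, where
$$\chi_j=(m_{1j},m_{2j}):\cS_j\to\cT_{1j}\times\cT_{2j}.$$
Each $\chi_j$ is a morphism by (N2), and a stable isomorphism by (N3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{upf}]
By induction, it suffices to treat the case $k=2$. Apply Theorem \ref{split} with $\cQ=\cR_i$ and $\cP=\prod_{l\neq i}\cR_l$. Since $\cR_i$ is prime, one of $\cQ_1$ and $\cQ_2$ is trivial. So $\pr_i\circ\theta^{-1}$ is equivalent to a morphism which depends on a single coordinate $y_j$, and we put $i$ in $I_j$. Then $\theta^{-1}\sim\chi_1\times\chi_2$ with $\chi_j:\cS_j\to\prod_{i\in I_j}\cR_i$, and (N3) applies. The sets $I_j$ are nonempty because the $\cS_j$ are nontrivial. Item $(\rm i)$ follows at once.

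For $(\rm ii)$, recall that $\cF(\cR)$ is the group of compression constants of the stable automorphisms of $\cR$, and that these constants are multiplicative under products and compositions. A stable automorphism of $\prod_i\cR_i$ is a product of stable isomorphisms $\cR_i\to\cR_{\pi(i)}$, for some permutation $\pi$. The product of their constants along the cycle of $i$ belongs to $\cF(\cR_i)$. This gives one inclusion, and the other one is clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{existence}]
Let $\cR$ be the orbit relation and let $d$ be the dimension of the complex. It is enough to show that $n\leq d$ whenever $\cR\cong\cR_1\times\dots\times\cR_n$ with nontrivial components. A decomposition of maximal length then consists of primes, and Corollary \ref{upf} gives uniqueness.

The Radon--Nikodym cocycle of the product is a coboundary. Restricting it to a typical slice shows that each $\cR_i$ is of type $\II$. After amplification, we may assume that all $\cR_i$ are of type $\II_1$ and that $\cR$ is isomorphic to their product. They are strongly ergodic, hence nonamenable \cite{CFW81}. By \cite[Theorem A]{BHI18}, the Bernoulli extension with base $[0,1]$ of a nonamenable ergodic p.m.p.\ relation contains the orbits of a free p.m.p.\ action of $\mathbf F_2$. The product of these extensions of the $\cR_i$ thus contains the orbits of a free action of $\mathbf F_2^n$. It is a class-bijective extension of $\cR$, so it is generated by a free action of $\Gamma$, and its geometric dimension is at most $d$.

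By \cite{Ga02}, geometric dimension does not increase on passing to a subrelation, $\ell^2$-Betti numbers vanish above it, and the $\ell^2$-Betti numbers of a free action are those of the group. Since $\beta_n^{(2)}(\mathbf F_2^n)=1$, we get $n\leq d$.
\end{proof}

\begin{rem}\label{shear}
Let $\mathbf F_2\subset\mathrm{SU}(2)$ be a subgroup with spectral gap \cite{LPS86}, and let $t_0$ be an element of infinite order in the diagonal torus $T$. Let $\cP$ be the strongly ergodic relation on $\mathrm{SU}(2)$ whose classes are the sets $\mathbf F_2\,x\,t_0^{\mathbf Z}$. Let $\cQ$ be the relation on $T$ generated by $t_0$. Then $(x,t)\mapsto(xt,t)$ is an automorphism of $\cP\times\cQ$. If it had the form given in Theorem \ref{refinement}, the class of $xtt'^{-1}$ would be essentially independent of $(t,t')$, which is absurd. So Theorem \ref{refinement} needs both components to be strongly ergodic.
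\end{rem}

\section{Proof of Theorem \ref{exchange}}

Theorem \ref{split} splits $\cQ$, but it only provides a family of decompositions of $\cP$, indexed by $z$. We have to show that this family is essentially constant.

A \emph{decomposition} of $\cP$ is a stable isomorphism $\varphi=(\varphi_1,\varphi_2):\cP\to\cP_1\times\cP_2$. We say that a homomorphism $f$ defined on $\cP$ \emph{factors through} $\varphi_1$ if
\begin{equation}\label{factors}
f(\varphi^{-1}(a_1,a_2))\sim f(\varphi^{-1}(a_1,a_2'))\quad\text{for a.e. }(a_1,a_2,a_2'),
\end{equation}
and similarly for $\varphi_2$.

\begin{lem}\label{countable}
A strongly ergodic relation $\cP$ on $(X,\mu_X)$ has a sequence of decompositions $\varphi^k$ with the following property. For every decomposition $\varphi$, there is $k$ such that $\varphi_j$ factors through $\varphi_j^k$ for $j=1,2$.
\end{lem}
\begin{proof}
To a homomorphism $f$, associate the family
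$$N(f)=\big(\{x\mid f(\gamma x)=f(x)\}\big)_{\gamma\in\Gamma_\cP}.$$
It lies in a countable power of the measure algebra of $X$, which is separable and metrizable. We claim that for every decomposition $\varphi$, every $f$ with $N(f)$ close enough to $N(\varphi_j)$ factors through $\varphi_j$. The lemma then follows from the Lindel\"of property of the set of all pairs $(N(\varphi_1),N(\varphi_2))$.

Take $j=1$ and suppose that $N(f_n)\to N(\varphi_1)$. Let $X_1$ and $X_2$ be the spaces of $\cP_1$ and $\cP_2$. The map $\varphi$ has a nonsingular section over a non-null set $E\subset X_1\times X_2$. Let $X_1'$ be the set of all $a_1$ whose slice in $E$ is non-null. Moving $a_2$ into this slice within its class, we get a nonsingular map $\chi:X_1'\times X_2\to X$ with $\chi\sim\varphi^{-1}$ and $\varphi_1(\chi(a_1,a_2))=a_1$.

For $\gamma\in\Gamma_{\cP_2}$, the points $\chi(a_1,a_2)$ and $\chi(a_1,\gamma a_2)$ are equivalent and have the same image under $\varphi_1$. So they have the same image under $f_n$ w.h.p. Since $\cP_2$ is strongly ergodic, Lemma \ref{fields} gives $f_n(\chi(a_1,a_2))=f_n(\chi(a_1,a_2'))$ w.h.p. Thus for $n$ large, $f_n$ satisfies \eqref{factors} on a non-null set. This set is invariant under $\cP_1\times\cP_2\times\cP_2$, hence conull.
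\end{proof}

\begin{proof}[Proof of Theorem \ref{exchange}]
Let $e:\cP\times\cQ\to\cS_1\times\cS_2$ be a stable isomorphism, and apply Theorem \ref{split} with $m=\pr_\cQ\circ e^{-1}$. By item $(\rm ii)$ and (N3), the map $e(\cdot,z)$ is a decomposition of $\cP$ for a.e.\ $z$. With $\varphi^k$ as in Lemma \ref{countable}, let $Z_k$ be the set of all $z$ such that $e_j(\cdot,z)$ factors through $\varphi_j^k$ for $j=1,2$. These sets are Borel and $\cQ$-invariant, and their union is conull. So one of them is conull.

Using the corresponding decomposition and item $(\rm i)$, we may assume that $\cP=\cP_1\times\cP_2$, that $\cQ=\cQ_1\times\cQ_2$, and that
$$e(a_1,a_2,u_1,u_2)=\big(e_1(a_1,u_1,u_2),\,e_2(a_2,u_1,u_2)\big)$$
with $m_j(e_j(a_j,u_1,u_2))\sim u_j$ almost everywhere. The map $(\id\times m_2)\circ e$ is a morphism into $\cS_1\times\cQ_2$, and it is equivalent to $(e_1,u_2)$. Hence for a.e.\ $u_2$, the map $e_1(\cdot,\cdot,u_2):\cP_1\times\cQ_1\to\cS_1$ is a morphism.

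Fix a typical $(a_2,u_2)$, and suppose that $e_1(a_1,u_1,u_2)\sim e_1(a_1',u_1',u_2)$ for two points of a suitable conull set. Applying $m_1$, we get $u_1\sim u_1'$. So $e_2(a_2,u_1,u_2)\sim e_2(a_2,u_1',u_2)$. Since $e$ is injective on classes, we conclude that $a_1\sim a_1'$. By (N3), we obtain $\cS_1\cong\cP_1\times\cQ_1$. The same argument gives $\cS_2\cong\cP_2\times\cQ_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{euclid}]
When $\cP$ is prime, one of the relations $\cP_1,\cP_2$ in Theorem \ref{exchange} is trivial, and the other one is stably isomorphic to $\cP$. This gives $(\rm i)$.

For $(\rm ii)$, the theorem gives $\cP\cong\cP_1\times\cP_2$ and $\cR\cong\cQ_1\times\cQ_2$, with $\cP\cong\cP_1\times\cQ_1$ and $\cS\cong\cP_2\times\cQ_2$. If $\cP_1$ is nontrivial, then $\cP_2$ and $\cQ_1$ are both trivial. If $\cP_1$ is trivial, then $\cP_2\cong\cP\cong\cQ_1$. In both cases, $\cR\cong\cS$.
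\end{proof}

\end{document}
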